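# Sampling the Negative Spherical Perceptron at Constraint Density $c/\Phi(\kappa)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample a uniformly random solution of the spherical perceptron with margin $\kappa\le 0$ in polynomial time and with vanishing total variation error, at every constraint density $\alpha\le c/\Phi(\kappa)$. The constant $c$ is absolute. The same algorithm estimates the Gardner volume within a factor $1+o(1)$. Sampling in this non-convex model had been predicted by the replica method but, to our knowledge, not proved. The order $1/\Phi(\kappa)$ is that of the shattering transition: for large $|\kappa|$, at a large constant multiple of this density, no stable algorithm samples.

The sampler simulates stochastic localization with a drift obtained by maximizing the TAP free energy, and then reweights its paths. We prove that the TAP free energy is strongly concave in a neighborhood that contains the true mean. We also prove that the true mean satisfies the TAP equation with bounded total error, despite the hard constraints.

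## 1. Introduction

This paper gives a polynomial-time sampler, accurate in total variation (TV), for the spherical perceptron with negative margin. Let $\sigma$ be the uniform probability measure on the unit sphere $\mathbb S\subset\mathbb R^n$. Let $G$ have independent rows $g_1,\dots,g_M\sim\mathcal N(0,I_n)$, where $M=\lfloor\alpha n\rfloor$. For a margin $\kappa=-k\le0$, the solution set is

$$S=\bigcap_{i\le M}C_i,\qquad C_i=\{x\in\mathbb S:\langle g_i,x\rangle\ge-k\}.$$

Its *Gardner volume* is $Z=\sigma(S)$, and the target is $\mu=\sigma(\cdot\mid S)$. On average a constraint removes a fraction $p=\Phi(\kappa)$ of the sphere, where $\Phi$ is the normal distribution function. The natural parameter is therefore the *load*

$$\lambda=\alpha\,\Phi(\kappa).$$

**Theorem 1.1** (Informal version of Theorem 7.1). *There is an absolute constant $\lambda_0>0$ such that the following holds for every fixed $\kappa\le0$ and $\alpha\le\lambda_0/\Phi(\kappa)$. With probability $1-o(1)$ over $G$, Algorithm 1 samples from $\mu$ with TV error $o(1)$ and estimates $Z$ within a factor $1+o(1)$, in polynomial time.*

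A short overlap-gap argument shows that this is the right scale. Call an algorithm $\mathcal A(G,\omega)\in\mathbb S$ with random seed $\omega$ *stable* if, for every $\varepsilon>0$, there is $\gamma>0$ with the following property. Resampling any fixed set of at most $\gamma M$ rows moves the output by more than $\varepsilon$ with probability $o(1)$.

**Theorem 1.2** (Obstruction at large load). *There is an absolute constant $\lambda_1$ such that the following holds for $\lambda\ge\lambda_1$ and $k\ge k_0(\lambda)$. With probability $1-o(1)$, $S$ is nonempty, and all but an exponentially small fraction of it lies in connected components of $\mu$-measure at most $e^{-n}$. Moreover, no stable algorithm samples from $\mu$ with expected TV error $o(1)$.*

The constants $\lambda_0$ and $\lambda_1$ do not match, and we do not locate the exact threshold.

### 1.1. The negative perceptron and sampling

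For $\kappa\ge0$ the perceptron is a convex problem, and its volume is given by Gardner's formula [Gar88, ST03]. For $\kappa<0$, the set $S$ is what remains of the sphere after many small caps are removed. It is a basic example of a non-convex neural network and a standard model of jamming [FP16].

Straziota, Demyanenko, Baldassi and Lucibello [SDBL25] predicted by the replica method that stochastic localization samples $\mu$ in essentially the replica-symmetric region. Theorem 1.1 proves that sampling is possible up to an absolute constant times the density at which $S$ shatters.

Convexity does not appear to reach this far. The measure $e^{-n\theta|x|^2/2}dx$ on the polytope $\{Gx\ge-k\}$ is log-concave when $\theta\ge0$. A first-order calculation, which we do not use, indicates that it concentrates near $\mathbb S$ when $\theta\approx1-\lambda k^2$. That route thus stops at load of order $k^{-2}$, whereas our bound on the load is independent of $k$.

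### 1.2. Sampling strategy

Stochastic localization [Eld13, EM22] reveals a sample from $\mu$ through Gaussian observations of increasing precision. Its drift is the conditional mean of the sample. We replace this mean by an approximate maximizer of the TAP free energy over an explicit ellipsoid.

The analysis bounds the Kullback–Leibler (KL) divergence between the ideal and simulated paths by a constant. Their likelihood ratio is computable up to the factor $Z$, so importance resampling turns the KL bound into a small TV error.

### 1.3. Technical challenges and contributions

**Concavity uniformly in the margin (§4).** The constraints contribute terms of size $\lambda k^2$ to the TAP Hessian, and these must cancel. We identify a term whose Gaussian mean is exactly constant, and control the remainder by Bennett's inequality and chaining.

**A local limit theorem for cavity fields (§5).** The force exerted by a hard constraint is a probability density evaluated at one point. We show that the cavity field is Gaussian in a weighted $C^1$ norm, with error controlled by the covariance of the cavity measure.

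**TAP accuracy without sharp overlap concentration (§6).** The squared covariance of any localization process is integrable in time. Together with §5, this bounds the total error in the TAP equation. No contiguity with a planted model and no replica-symmetric formula is needed.

### 1.4. Prior work

**Perceptrons.** Montanari, Zhong and Zhou [MZZ21] showed that, as $\kappa\to-\infty$, solutions exist up to load $(1+o(1))\log k$, and that a linear program finds one up to load $1+o(1)$. Message-passing algorithms for finding solutions are studied in [ES22, HSS26]. These works do not sample from $\mu$. For the symmetric *binary* perceptron, stable algorithms cannot sample at any positive density [EG24].

**Algorithmic stochastic localization.** The method was introduced for the Sherrington–Kirkpatrick (SK) model in [EMS22], and gives TV guarantees for spherical spin glasses [HMP24]. Davies, Lee, Sandhu and Shi [DLSS26] showed how to correct a localization sampler with $O(1)$ KL error by reweighting; see also [LSS26]. We use this principle, with the path likelihood ratio as the weight.

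Li [Li26] combines constrained TAP optimization with an integrated bound on the TAP error for SK and $\mathbb Z_2$ synchronization, and our outline is similar. Simulated annealing also samples SK for $\beta<1$ [DHMR26]. All of these results concern polynomial Hamiltonians.

| Work | Task | Guarantee | Load as $\kappa\to-\infty$ |
|---|---|---|---|
| [MZZ21] | find one solution | theorem | $1-o(1)$ |
| [SDBL25] | sample | replica prediction | replica-symmetric region |
| **This work** | sample, estimate $Z$ | theorem, $o(1)$ error | absolute constant $\lambda_0$ |

**Other tools.** The TAP equation for the perceptron goes back to Mézard [Méz89]. Lemma 3.1 adapts an argument of Talagrand [Tal11, Ch. 8], and Lemma 6.3(a) is a discrete form of a bound in [Eld20, EM22]. Appendix A uses planting [AC08] and the overlap-gap method [Gam21].

### 1.5. Organization of the paper

Section 2 gives the algorithm and four desiderata. Sections 3–6 establish them, and §7 proves the main theorem. Appendix A proves Theorem 1.2.

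### 1.6. Notation

We write $\varphi=\Phi'$ and take $n$ large with $\alpha,k$ fixed. The constants $C,c>0$ are absolute unless stated otherwise, while $\lesssim$ and $\asymp$ may hide dependence on $\alpha,k$. A quantity is *negligible*, written $\mathrm{negl}$, if it is $O(e^{-n^c})$ for some $c>0$.

We fix a small absolute constant $\rho\le1/200$, set $\eta=\rho^2/3200$, and choose $\lambda_0$ last. A superscript $(i)$ refers to the system without constraint $i$. We use repeatedly that a cap of angular radius $\theta\le\pi/2$ has $\sigma$-measure at most $\sin^{n-1}\theta$.

Algorithms use real arithmetic. They may evaluate, invert and sample from the explicit one-dimensional functions and distributions that appear below.

## 2. Localization, the TAP free energy and sampling

### 2.1. The ideal process

For $y\in\mathbb R^n$, put

$$Z_0(y)=\int e^{n\langle y,x\rangle}d\sigma,\qquad \sigma_y(dx)=\frac{e^{n\langle y,x\rangle}}{Z_0(y)}\sigma(dx),\qquad \mu_y=\sigma_y(\cdot\mid S).$$

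Let $m(y)$ be the mean of $\mu_y$. Computing $Z_0(y)$ and sampling from $\sigma_y$ are one-dimensional problems.

Draw $x^*\sim\mu$ and an independent Brownian motion $B$, and set $Y_t=tx^*+B_t/\sqrt n$. Given $G$ and the observations up to time $t$, the law of $x^*$ is $\mu_{Y_t}$. We use the grid $t_j=jh\in[0,T]$, where $h=1/(4n)$ and $T=n^8$.

The symbols $\mathbb P,\mathbb E$ include the randomness of $G$, and quantities involving $\mu$ are restricted to $\{Z>0\}$. By Bayes' rule, for fixed $G$,

$$\frac{d\,\mathrm{Law}(Y_t\mid x^*\sim\mu)}{d\,\mathrm{Law}(Y_t\mid x^*\sim\sigma)}(y)=\frac{\sigma_y(S)}{Z}.\tag{2.1}$$

### 2.2. The TAP free energy

For $s\sim\mathcal N(0,1)$, define

$$R(z)=\frac{\varphi(z)}{\Phi(z)},\qquad H(z)=z+R(z)=\mathbb E[z-s\mid s\le z].$$

Then $H'=1-RH=\mathrm{Var}(s\mid s\le z)\in(0,1)$, and $H$ maps $\mathbb R$ onto $(0,\infty)$. Define $F$ and $U$ on $(0,\infty)$ by

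$$F(H(z))=R(z),\qquad U(H(z))=\log\Phi(z)+\tfrac12R(z)^2.$$

Differentiating gives $U'=F$ and $F'(\zeta)=-\zeta F(\zeta)/H'(z)$ at $\zeta=H(z)$.

As $z\to-\infty$, we have $H\sim1/|z|$, $R\sim|z|$ and $H'\sim z^{-2}$. As $z\to\infty$, we have $R=\varphi(z)(1+O(\varphi(z)))$. Also $R(z)\ge\varphi(\max(z,0))\ge\varphi(H(z))$. Consequently

$$\begin{gathered}\varphi(\zeta)\le F(\zeta)\le1/\zeta,\qquad \zeta F(\zeta)\le-F'(\zeta)\le C/\zeta^2,\\ -F'(\zeta)\ge c/\zeta^2\ \ (\zeta\le2),\qquad F(\zeta)-\varphi(\zeta)\le C\zeta e^{-\zeta^2}\ \ (\zeta\ge1).\end{gathered}\tag{2.2}$$

For $|m|<1$, let $\delta(m)=1-|m|^2$ and $J(m)=-\frac12\log\delta(m)$. The TAP free energy is

$$\mathcal F_y(m)=\langle y,m\rangle-J(m)+\frac1n\sum_iU(\zeta_i(m)),\qquad \zeta_i(m)=\frac{\langle g_i,m\rangle+k}{\sqrt{\delta(m)}}.$$

Let $m_0=m_0(y)$ maximize $\langle y,m\rangle-J(m)$, and let $J^*(y)$ be the maximum. With $\delta_0=\delta(m_0)$, we have $m_0=\delta_0y$ and $\delta_0\asymp1/(1+|y|)$. We use the local norm

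$$\|v\|^2=\nabla^2J(m_0)[v,v]=\frac{|v|^2}{\delta_0}+\frac{2\langle m_0,v\rangle^2}{\delta_0^2}.$$

Its dual norm satisfies $\frac12\delta_0|w|\le\|w\|_*\le\sqrt{\delta_0}\,|w|$ and $\|m_0\|_*\le\delta_0$. Define the convex sets

$$K_y=\{m:\|m-m_0\|\le\rho\},\qquad \mathcal D_y=\{m\in K_y:\langle g_i,m\rangle>-k\text{ for all }i\}.$$

Expanding $\delta(m)$ around $m_0$ shows that, on $K_y$,

$$\delta(m)=(1+O(\rho))\delta_0,\qquad \nabla^2J(m)[v,v]=(1+O(\rho))\|v\|^2,\qquad \|m\|_*\le2\delta_0.\tag{2.3}$$

### 2.3. Algorithm

To compute the drift $\hat m(y)$, run $n^5$ steps of the ellipsoid method [GLS88] for maximizing $\mathcal F_y$ over $\mathcal D_y$, starting from the unit ball. Return the feasible center with the largest value, or $m_0$ if there is none.

> **Algorithm 1 (Perceptron sampler).** *Input:* $G$, $k$ and a number of proposals $N$.
>
> Repeat steps 1–3 independently $N$ times.
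>
> 1. Set $Y_0=0$. For each $t_j<T$, put $\hat m_j=\hat m(Y_{t_j})$ and draw $Y_{t_{j+1}}-Y_{t_j}\sim\mathcal N(h\hat m_j,\frac hnI)$.
> 2. Draw $x\sim\sigma_{Y_T}$.
> 3. Compute
> $$W=\mathbf 1_S(x)\,Z_0(Y_T)\exp\Big(-\frac{nT}2-n\sum_j\langle\hat m_j,Y_{t_{j+1}}-Y_{t_j}\rangle+\frac{nh}2\sum_j|\hat m_j|^2\Big).$$
>
> *Output:* one of the $N$ points $x$, chosen with probability proportional to its weight (arbitrarily if all weights vanish), and the average weight $\hat Z$.

### 2.4. Desiderata

Let $X_i=\mu^{(i)}(C_i)$. Let $\mathcal G$ be the event that

$$Z\ge e^{-\eta n/2},\qquad \|G\|_{\rm op}\le(2+\sqrt\alpha)\sqrt n,\qquad \min_i|g_i|\ge1,\qquad \min_iX_i\ge e^{-\sqrt n}.$$

Let $\mathcal G_t$ be the event that $\mathcal G$ holds, $\sigma_{Y_t}(S)\ge e^{-\eta n}$, and $|Y_t|^2$ is within a factor $2$ of $t(1+t)$. On $\mathcal G_t$ we have $\delta_0(Y_t)\asymp1/(1+t)$.

For $\lambda\le\lambda_0$ we prove the following, uniformly over grid times.

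- **(d1) Typicality** (Corollary 3.4). The event $\mathcal G_t$ fails with negligible probability.
- **(d2) Concavity** (Proposition 4.1). Outside a negligible event, $\nabla^2\mathcal F_{Y_t}(m)[v,v]\le-\frac12\|v\|^2$ for all $m\in\mathcal D_{Y_t}$ and all $v$.
- **(d3) Accuracy** (Proposition 6.4). Writing $y_j=Y_{t_j}$,
$$\sum_{t_j<T}nh\,\mathbb E\Big[\min\big\{1,\ \delta_0(y_j)\,\|\nabla\mathcal F_{y_j}(m(y_j))\|_*^2\big\};\ \mathcal G_{t_j}\Big]\lesssim1.$$
- **(d4) Termination** (Corollary 3.4). We have $\mathbb P(\sigma_{Y_T}(S)<\frac12)\lesssim n^{-1/2}$.

## 3. A priori estimates from the volume

**Lemma 3.1** (Adding one constraint). *Fix $A>0$ and $r\in(0,1)$ with $e^A\sqrt{1-r^2}<1$. Let $\nu\le e^{An}\sigma$ be a probability measure, and let $X=\nu(\langle g,x\rangle\ge-k)$ for $g\sim\mathcal N(0,I_n)$. Then $\mathbb E(1-X)=p$,*

$$\mathbb E(1-X)^2\le e^{-k^2/(1+r)}+\mathrm{negl},\qquad \mathbb P(X\le\varepsilon)\le C_r\,\varepsilon^{(1-r)/(2r)}\quad\text{for }\varepsilon\ge e^{-\sqrt n}.$$

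*Proof.* The first identity follows from Fubini's theorem. By the cap bound, two independent samples from $\nu$ have overlap above $r$ with exponentially small probability. If the overlap is at most $r$, the sum of their projections on $g$ has variance at most $2+2r$. Both violate the constraint only if this sum is below $-2k$, which gives the second bound.

For the tail bound, assume $\varepsilon\le1/2$ and take $q=\lfloor1/\varepsilon\rfloor$ samples. On $\{X\le\varepsilon\}$, all of them violate the constraint with probability at least $1/4$. Their overlaps are all at most $r$, except with exponentially small probability. When they are, Slepian's inequality bounds the probability that all $q$ projections are negative by

$$\mathbb P\big(\sqrt r\,\xi_0+\sqrt{1-r}\max_{1\le l\le q}\xi_l<0\big)\le\mathbb P\big(\max_l\xi_l\le\sqrt{\log q}\big)+q^{-(1-r)/(2r)},$$

where the $\xi_l$ are independent standard Gaussians. The first term on the right is at most $e^{-cq^{1/3}}$. ∎

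Taking $A=\eta$ and $r=\rho$, we obtain, on $\{Z^{(i)}\ge e^{-\eta n}\}$,

$$\mathbb P_{g_i}(X_i<e^{-\sqrt n})=\mathrm{negl},\qquad \mathbb E_{g_i}\big[X_i^{-4};\ X_i\ge e^{-\sqrt n}\big]\le C.\tag{3.1}$$

**Lemma 3.2** (Volume lower bound). *For each $A>0$ there are $C_A,c_A>0$ with the following property. If $\lambda':=(1+C_Ae^{-c_Ak^2})\lambda<A$, then $Z\ge e^{-\lambda'n-\sqrt n}$ outside a negligible event.*

*Proof.* Take $r$ as in Lemma 3.1. Choose $q>1$ and $c_A>0$ with $(1-1/q)/(1+r)\ge\frac12+2c_A$. Then choose $\theta\in(0,1)$ with $\theta q<(1-r)/(2r)$.

On $\{X\ge\frac12\}$, use $X^{-\theta}\le1+\theta(1-X)+C(1-X)^2$. On $\{X<\frac12\}$, use Hölder's inequality with exponent $q$ and $\mathbb P(X<\frac12)\le4\mathbb E(1-X)^2$. Since $p\ge ce^{-k^2/2}/(1+k)$, a suitable $C_A$ gives

$$\mathbb E[X^{-\theta};\ X\ge e^{-\sqrt n}]\le\exp(\theta\lambda'/\alpha).$$

Put $Z_j=\sigma(C_1\cap\dots\cap C_j)$. Stop when $Z_j<e^{-An}$, and kill the process if $Z_{j+1}/Z_j<e^{-\sqrt n}$. Killing has negligible probability by Lemma 3.1.

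The stopped and killed process $Z_j^{-\theta}e^{-\theta\lambda'j/\alpha}$ is a nonnegative supermartingale. It therefore stays below $e^{\theta\sqrt n}$ with probability at least $1-e^{-\theta\sqrt n}$. In that case, if the process is not killed, $Z_j\ge e^{-\lambda'n-\sqrt n}>e^{-An}$ throughout, so it is never stopped. ∎

**Lemma 3.3** (Measures with bounded density). *Let $|y|\le n^9$, and let $\nu\le e^{\eta n}\sigma_y$ be a probability measure with mean $m$. Put $\delta=\delta(m)$. For $x\sim\nu$, let $u=(x-m)/\sqrt\delta$ and $a=|u|^2-1$, and let $u'$ be an independent copy of $u$. Then:*

1. *$\|m-m_0\|\le\rho/10$.*
2. *$\mathbb P(|a|>\rho)+\mathbb P(|\langle u,u'\rangle|>\rho)\le e^{-cn}$.*
3. *$\mathbb E[|u-u'|^{-8};\ |u-u'|\le1]\le e^{-cn}$.*
4. *$\nu\le e^{Cn\log n}\sigma$.*

*Proof.* *Laplace estimate.* Under $\sigma$, one coordinate has density proportional to $(1-s^2)^{(n-3)/2}$, with normalizing constant of order $\sqrt n$. Bound the integrand of $Z_0$ above by its maximum, and below on an interval of length $n^{-C}$ at $|m_0|$. This gives

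$$\log Z_0(y)=nJ^*(y)+O(\log n)\qquad\text{for }|y|\le n^{10}.\tag{3.2}$$

*Linear statistics.* By (2.3) and convexity,

$$J(m_0+v)-J(m_0)-\langle y,v\rangle\ge\tfrac14\min(\|v\|^2,\rho\|v\|).$$

Hence $J^*(y+w)-J^*(y)-\langle w,m_0\rangle\le\|w\|_*^2$ when $\|w\|_*\le\rho/4$. Set $r=\rho/20$, so that $\eta=r^2/8$. Chernoff's bound and (3.2) give, for each $w\ne0$,

$$\nu\big(|\langle w,x-m_0\rangle|\ge r\|w\|_*\big)\le e^{\eta n}\,n^Ce^{-nr^2/4}\le e^{-cn}.$$

Taking expectations yields $|\langle w,m-m_0\rangle|\le2r\|w\|_*$, which is (1).

It follows that $|\langle w,x-m\rangle|\le3r\|w\|_*$ except with probability $e^{-cn}$. Since $|x|=1$, we have

$$a=-2\langle m,x-m\rangle/\delta.\tag{3.3}$$

The choice $w=m$ proves the first bound in (2). For the second, condition on $u'$ with $|u'|^2\le2$ and take $w=u'$.

*Small balls.* We have $|y|-J^*(y)\le\frac12-\frac12\log\delta_0$. By (3.2), the density of $\nu$ with respect to $\sigma$ is at most $n^Ce^n\delta_0^{-n/2}$, which proves (4). The cap bound then gives $\mathbb P(|u-u'|\le\varepsilon)\le n^C(C\varepsilon)^{n-1}$ for $\varepsilon\le1$. Also $\mathbb P(|u-u'|\le1)\le Ce^{-cn}$ by (2). Summing over dyadic $\varepsilon$ proves (3). ∎

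**Corollary 3.4.** *For small enough $\lambda_0$, desiderata (d1) and (d4) hold.*

*Proof.* Lemma 3.2 with $A=\eta/4$, estimate (3.1), and standard Gaussian bounds show that $\mathcal G$ fails with negligible probability. By (2.1),

$$\mathbb P\big(\mathcal G,\ \sigma_{Y_t}(S)<e^{-\eta n}\big)\le e^{-\eta n/2}.$$

The condition on $|Y_t|$ follows from Gaussian concentration. This proves (d1).

For (d4), let $E_i=\{x:0\le\langle g_i,x\rangle+k\le n^{-3}\}$. Then $\mu(E_i)=\mu^{(i)}(E_i)/X_i$ and $\mathbb E_{g_i}\mu^{(i)}(E_i)^2\le n^{-3}$. By Cauchy–Schwarz and (3.1), $\mathbb P(x^*\in E_i,\ \mathcal G)\lesssim n^{-3/2}$. So, with probability $1-O(n^{-1/2})$, the point $x^*$ has slack at least $n^{-3}$ in every constraint.

Outside a negligible event, $|Y_T/T-x^*|\le2n^{-4}$. Lemma 3.3 applied to $\sigma_{Y_T}$ then places half of its mass within $O(n^{-4})$ of $x^*$. Since $|g_i|\lesssim\sqrt n$, this mass lies in $S$. ∎

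## 4. Concavity of the TAP free energy

Every constant in this section is absolute. This is what makes $\lambda_0$ independent of the margin.

**Proposition 4.1.** *For $\lambda\le\lambda_0$ and each fixed $y$, with probability at least $1-Ce^{-n}$ over $G$,*

$$\nabla^2\mathcal F_y(m)[v,v]\le-\tfrac12\|v\|^2\qquad\text{for all }m\in\mathcal D_y,\ v\in\mathbb R^n.$$

On $\mathcal G$, the density in (2.1) is at most $e^{\eta n/2}$. Thus this proposition and (d1) imply (d2).

*Proof.* Let $\mathcal T=K_y\times\{v:\|v\|\le1\}$ and $\ell=k\sqrt{\delta_0}$. For $(m,v)\in\mathcal T$ and one row $g$, write $\delta=\delta(m)$ and

$$\zeta=\frac{\langle g,m\rangle+k}{\sqrt\delta},\qquad b=\frac{\langle m,v\rangle}\delta,\qquad d=\frac{|v|^2}\delta+b^2,\qquad \gamma=\frac{\langle g,v\rangle}{\sqrt\delta}+b\zeta.$$

By (2.3), $|b|\le1$ and $d\le2$. The first two derivatives of $\zeta$ in direction $v$ are $\gamma$ and $2b\gamma+d\zeta$. The second derivatives of $U(\zeta)$ and $\Phi(\zeta)$ are therefore

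$$X=F'(\zeta)\gamma^2+F(\zeta)(2b\gamma+d\zeta),\qquad X_0=\varphi(\zeta)(-\zeta\gamma^2+2b\gamma+d\zeta).$$

For every $|m|<1$ we have $\mathbb E\,\Phi(\zeta)=\Phi(k)$, because $\langle g,m\rangle$ has variance $1-\delta$. Differentiating twice gives the key cancellation

$$\mathbb EX_0=0.\tag{4.1}$$

*A majorant that is bounded above.* For $0<\zeta\le2$, maximizing over $\gamma$ and using (2.2) gives $X\le C$. For $\zeta\ge1$, the inequality $F'\le-\zeta F$ gives

$$X-X_0\le(F-\varphi)(-\zeta\gamma^2+2b\gamma+d\zeta)\le Ce^{-0.9\zeta^2}.$$

Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\Gamma=C_1(1+\ell)$ for a large constant $C_1$, and let $\bar\gamma$ be $\gamma$ clipped to $[-\Gamma,\Gamma]$. For $\zeta\ge1$, clipping can only increase $-\zeta\gamma^2+2b\gamma$. Hence, for a suitable $C_2$, the function

$$\Psi=\chi(\zeta)\varphi(\zeta)(-\zeta\bar\gamma^2+2b\bar\gamma+d\zeta)+C_2e^{-0.9\zeta^2}$$

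satisfies $X\le\Psi$ whenever $\zeta>0$. For all real $\zeta$, it satisfies $\Psi\le C$ and $|\Psi|\le C\Gamma^2e^{-0.45\zeta^2}$.

*Gaussian tilts.* For $\theta\in[\frac12,1]$, put $\beta=\delta+2\theta(1-\delta)\in[1,2]$. Direct integration gives

$$\mathbb Ee^{-\theta\zeta^2}=\sqrt{\delta/\beta}\,\exp\Big(-\frac{k^2}2-\frac{(2\theta-1)\delta k^2}{2\beta}\Big).$$

Since $\alpha\le C\lambda(1+k)e^{k^2/2}$, it follows that

$$\alpha\,\mathbb Ee^{-\theta\zeta^2}\le C\lambda(1+\ell)e^{-(2\theta-1)\ell^2/8}.\tag{4.2}$$

Under the law tilted by $e^{-\theta\zeta^2}$, the vector $g$ is Gaussian with mean $-2\theta km/\beta$ and covariance at most $I$. So $\zeta$ has mean $k\sqrt\delta/\beta$ and variance at most $1$. For $\|w\|\le1$, the form $\langle g,w\rangle/\sqrt\delta$ has mean $O(\ell)$ and variance $O(1)$, because $|\langle m,w\rangle|\le2\delta_0$.

*Mean and variance.* Pointwise,

$$\Psi-X_0\le Ce^{-0.9\zeta^2}+|X_0|\mathbf 1_{\{\zeta\le2\}}+C\varphi(\zeta)(1+|\zeta|)\gamma^2\mathbf 1_{\{|\gamma|>\Gamma\}}.$$

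Apply (4.2) with $\theta=0.9$ to the first term. For the other two, use the tilt $\theta=\frac12$. Under that tilt, the events $\{\zeta\le2\}$ and $\{|\gamma|>\Gamma\}$ have probability at most $Ce^{-c\ell^2}$, so Cauchy–Schwarz absorbs the polynomial factors in $\ell$. Together with (4.1) and the bound on $|\Psi|$, this gives

$$\alpha\,\mathbb E\Psi\le C\lambda,\qquad \alpha\,\mathbb E\Psi^2\le C\lambda e^{-\ell^2/20}.\tag{4.3}$$

Let $\mathcal S(m,v)=\frac1n\sum_i(\Psi_i-\mathbb E\Psi_i)$, where $\Psi_i$ corresponds to row $g_i$. Bennett's inequality [BLM13, Thm. 2.9] applies to independent variables bounded above by $B$ whose second moments sum to at most $V$. It bounds the probability of an upward deviation $s$ by $\exp(-\frac sB\log\frac{sB}{eV})$. Thus

$$\mathbb P\big(\mathcal S(m,v)\ge\tfrac1{10}\big)\le\exp\big(-cn(\log(1/\lambda)+\ell^2-C)\big).\tag{4.4}$$

*Increments.* Give $\mathcal T$ the maximum of the two local norms. Along a unit-speed segment with velocity $(\dot m,\dot v)$, the derivatives of $b$, $d$ and $\log\delta$ are bounded. The chain rule gives, almost everywhere,

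$$|\dot\Psi|\le C\Gamma^2e^{-0.45\zeta^2}\Big(1+\frac{|\langle g,v\rangle|+|\langle g,\dot m\rangle|+|\langle g,\dot v\rangle|}{\sqrt\delta}\Big).$$

The tilt $\theta=0.9$ yields $\alpha\,\mathbb E|\dot\Psi|^q\le q!\,L^q$ for all integers $q\ge2$, where $L=C\Gamma^3$. Integrate along the segment and apply Bernstein's inequality. For two points at distance $\varepsilon$ and any $s\ge1$, the corresponding values of $\mathcal S$ differ by more than $CL\varepsilon s$ with probability at most $2e^{-sn}$.

*Chaining.* Take nets of $\mathcal T$ at scales $\varepsilon_j=2^{-j}cL^{-2}$, of sizes at most $(3/\varepsilon_j)^{2n}$. Link each point to a nearest point of the preceding net, and use $s=C\log(3/\varepsilon_j)$ for the links at level $j$. With probability $1-Ce^{-n}$, the total increment along every chain is at most

$$\sum_jCL\varepsilon_j\log(3/\varepsilon_j)\le\tfrac1{10}.$$

The coarsest net has at most $\exp(Cn(1+\log(1+\ell)))$ points. For small $\lambda_0$, uniformly in $\ell$, (4.4) shows that $\mathcal S\le\frac1{10}$ on this net with probability $1-e^{-n}$.

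Therefore $\frac1n\sum_i\Psi_i\le C\lambda+\frac15\le\frac14$ throughout $\mathcal T$. Since $\nabla^2J(m)[v,v]\ge\frac34\|v\|^2$, the proposition follows. ∎

## 5. A local limit theorem for cavity fields

Let $\nu,u,a$ be as in Lemma 3.3. Define

$$\Sigma=\mathbb E\,uu^{\mathsf T},\qquad \mathsf v^2=\operatorname{Tr}\Sigma^2+(\mathbb Ea^2)^2,\qquad \psi=(1,u,a)\in\mathbb R^{n+2}.$$

Then $\mathbb E\psi=\mathbf e:=(1,0,0)$ and $|\psi|\le n^C$. Since $\operatorname{Tr}\Sigma=1$, we have $\mathsf v\ge n^{-1/2}$.

For fixed $g$, put $s=-\langle g,u\rangle$. Let $f_\psi=(f,f_u,f_a)$ be the density of the vector-valued measure $\mathbb E_\nu[\psi;\ s\in\cdot\,]$. Split it as $f_\psi^{\rm reg}+f_\psi^{\rm ex}$ according to whether $|a|\le\rho$ or $|a|>\rho$.

**Proposition 5.1.** *There is $\Delta=\Delta(g)\ge0$ with $\|\Delta\|_{L^4}\le C\mathsf v$ such that the following holds outside a negligible set of $g\sim\mathcal N(0,I_n)$. Both parts of $f_\psi$ are $C^1$ and supported in $[-n^C,n^C]$, the $C^1$ norm of $f_\psi^{\rm ex}$ is negligible, and for every $s\in\mathbb R$,*

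$$|f_\psi(s)-\varphi(s)\mathbf e|+|f_\psi'(s)-\varphi'(s)\mathbf e|\le\Delta e^{-0.4s^2}+\mathrm{negl}.$$

*Proof.* The support claim holds when $|g|\le n$.

*The exceptional part.* Its Fourier transform at $\xi$ has second moment at most

$$n^C\,\mathbb E\big[e^{-\xi^2|u-u'|^2/2};\ |a|>\rho\big]\le\mathrm{negl}\cdot(1+|\xi|)^{-8},$$

by Lemma 3.3(2)–(3). Fourier inversion and Markov's inequality give the claim about $f_\psi^{\rm ex}$.

*Low frequencies.* For $w=\tau+i\xi$ with $|\tau|\le n^{1/10}$, put

$$\mathcal M(w)=\mathbb E_\nu[\psi e^{ws};\ |a|\le\rho].$$

Suppose first that $|\xi|\le n^{1/5}$. The Wiener chaos components of $\mathcal M(w)$, as a function of $g$, are

$$\mathcal M_j=e^{w^2/2}\,\frac{w^j}{j!}\,\mathbb E_\nu\big[\psi\,e^{w^2a/2}:\!s^j\!:\,;\ |a|\le\rho\big].$$

Here the Wick powers satisfy $\mathbb E_g[:\!s^j\!:\,:\!s'^j\!:]=j!\,\langle u,u'\rangle^j$, where $s'=-\langle g,u'\rangle$. Write $\Theta=(1+|w|)^4\,|e^{w^2/2}|\,e^{2\rho|w|^2}$.

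For $j=0$, expand $e^{w^2a/2}$ to first order. We have $\mathbb Ea^2\le\mathsf v$ and $|\mathbb E\,ua|^2\le\|\Sigma\|_{\rm op}\mathbb Ea^2\le\mathsf v^2$. Removing the restriction $|a|\le\rho$ from the first two terms has a negligible effect. Hence $|\mathcal M_0-e^{w^2/2}\mathbf e|\le C\mathsf v\Theta$.

For $j=1$, we use the Hilbert–Schmidt bounds

$$\|\mathbb E\,\psi\otimes u\|_{\rm HS}^2=\operatorname{Tr}\Sigma^2+|\mathbb E\,au|^2\le2\mathsf v^2,\qquad \|\mathbb E\,V\otimes u\|_{\rm HS}^2\le\|\Sigma\|_{\rm op}\,\mathbb E|V|^2.$$

Apply the second with $V=\psi(e^{w^2a/2}-1)\mathbf 1_{\{|a|\le\rho\}}$. This gives $\|\mathcal M_1\|_{L^2}\le C\mathsf v\Theta$.

For $j\ge2$, let $\varrho=\langle u,u'\rangle$. Restricting the expectation to $|a|,|a'|\le\rho$,

$$\sum_{j\ge2}3^j\|\mathcal M_j\|_{L^2}^2\le C|e^{w^2/2}|^2e^{\rho|w|^2}|w|^4\,\mathbb E\big[\varrho^2e^{3|w|^2|\varrho|}\big]\le C\mathsf v^2\Theta^2.$$

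Indeed, $\mathbb E\varrho^2=\operatorname{Tr}\Sigma^2$, and pairs with $|\varrho|>\rho$ contribute at most $e^{-cn+C|w|^2}$.

Nelson's hypercontractive inequality [Jan97, Ch. 5] states that $\|\sum_jV_j\|_{L^4}^2\le\sum_j3^j\|V_j\|_{L^2}^2$ for chaos components $V_j$. It holds for Hilbert-space values because the Ornstein–Uhlenbeck semigroup is positive. Since $\rho\le1/200$, we conclude that

$$\|\mathcal M(w)-e^{w^2/2}\mathbf e\|_{L^4}\le C\mathsf v\,e^{0.52\tau^2-0.48\xi^2}.\tag{5.1}$$

*High frequencies.* For $|\xi|>n^{1/5}$, Gaussian integration and Lemma 3.3(3) give

$$\mathbb E_g|\mathcal M(w)|^2\le Ce^{3\tau^2}\,\mathbb Ee^{-\xi^2|u-u'|^2/2}\le\mathrm{negl}\cdot(1+|\xi|)^{-8}.\tag{5.2}$$

*Inversion.* Define

$$\Delta=C\sum_{\tau\in\mathbb Z,\ |\tau|\le n^{1/10}}e^{-0.55\tau^2}\int_{|\xi|\le n^{1/5}}(1+|w|)\,|\mathcal M(w)-e^{w^2/2}\mathbf e|\,d\xi.$$

By (5.1), $\|\Delta\|_{L^4}\le C\mathsf v$. For each $\tau$ in the sum,

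$$f_\psi^{\rm reg}(s)-\varphi(s)\mathbf e=\frac1{2\pi}\int e^{-ws}\big(\mathcal M(w)-e^{w^2/2}\mathbf e\big)\,d\xi.$$

Differentiating in $s$ multiplies the integrand by $-w$. By (5.2), the high frequencies are negligible outside a negligible event.

Choose the admissible $\tau$ nearest to $s$. For $|s|\le n^{1/10}$, we have $e^{-\tau s+0.55\tau^2}\le Ce^{-0.4s^2}$. For larger $|s|$ this factor is negligible, and by Markov's inequality so is its product with $\Delta$ outside a negligible event. ∎

## 6. Accuracy of the TAP equation

Fix $y=Y_t$. In this section $m=m(y)$, $\delta=\delta(m)$ and $\zeta_i=\zeta_i(m)$. Since $m$ is the mean of a density on $S$, every $\zeta_i$ is positive. Define the boundary quantities

$$\pi_i=\lim_{\varepsilon\downarrow0}\frac{\mu_y(\langle g_i,x\rangle+k\le\varepsilon)}\varepsilon,\qquad b_i=\lim_{\varepsilon\downarrow0}\frac{\mathbb E_{\mu_y}[x-m;\ \langle g_i,x\rangle+k\le\varepsilon]}\varepsilon.$$

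The error in the force exerted by constraint $i$ is $r_i=F(\zeta_i)-\sqrt\delta\,\pi_i$.

### 6.1. An exact identity for the gradient

**Lemma 6.1.** *Almost surely on $\mathcal G_t$,*

$$\|\nabla\mathcal F_y(m)\|_*^2\lesssim\frac1n\sum_i\big(1+\zeta_i(m_0)^2\big)\big(r_i^2+|b_i|^2\big)+\delta_0\mathrm{Var}_{\mu_y}\langle y,x\rangle+n^{-2}.$$

*Proof.* Almost surely the faces of $S$ meet transversally. The tangent field $w-\langle w,x\rangle x$ has divergence $-(n-1)\langle w,x\rangle$. The divergence theorem on $S$, with weight $e^{n\langle y,x\rangle}$, therefore gives

$$y+\frac1n\sum_i\pi_ig_i=\Lambda m+e,$$

where

$$\Lambda=1-\frac1n+\langle y,m\rangle-\frac kn\sum_i\pi_i,\qquad e=\mathrm{Cov}_{\mu_y}(x,\langle y,x\rangle)-\frac kn\sum_ib_i.$$

Taking the inner product with $m$ yields

$$\Lambda\delta=1-\frac1n-\frac1n\sum_i\sqrt\delta\,\pi_i\zeta_i+\langle e,m\rangle.$$

Substitute both identities into

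$$\nabla\mathcal F_y(m)=y-\frac m\delta+\frac1n\sum_iF(\zeta_i)\Big(\frac{g_i}{\sqrt\delta}+\frac{\zeta_im}\delta\Big).$$

The result is

$$\nabla\mathcal F_y(m)=\frac1n\sum_ir_i\Big(\frac{g_i}{\sqrt\delta}+\frac{\zeta_im}\delta\Big)+e+\Big(\langle e,m\rangle-\frac1n\Big)\frac m\delta.\tag{6.1}$$

By Lemma 3.3(1), $m\in K_y$. Hence $\|m/\delta\|_*\le C$ and

$$|\zeta_i|\lesssim|\zeta_i(m_0)|+|\langle g_i,m-m_0\rangle|/\sqrt{\delta_0}.$$

The operator norm bound on $G$ gives $|\sum_ir_ig_i|^2\lesssim n\sum_ir_i^2$ and $\sum_i\langle g_i,m-m_0\rangle^2\lesssim n\delta_0$. Finally, $|\mathrm{Cov}(x,\langle y,x\rangle)|^2\le\delta\,\mathrm{Var}\langle y,x\rangle$. Apply Cauchy–Schwarz to (6.1). ∎

### 6.2. The error from one constraint

Fix $i$. On $\mathcal G_t$, Lemma 3.3 applies to the cavity measure $\nu=\mu_y^{(i)}$. Denote its mean by $m'$ and put $\delta'=\delta(m')$. Use the notation of §5 with $g=g_i$, and set

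$$z=\frac{\langle g_i,m'\rangle+k}{\sqrt{\delta'}},\qquad D=\nu(C_i)=\int_{-\infty}^zf.$$

**Lemma 6.2.** *On $\mathcal G_t$, whenever the conclusion of Proposition 5.1 holds for $g_i$,*

$$D\,(r_i^2+|b_i|^2)\lesssim\Delta^2e^{-z^2/10}+\mathrm{negl}.$$

*Proof.* Put

$$\bar u=\frac1D\int_{-\infty}^zf_u,\qquad \zeta'=\frac1D\int_{-\infty}^z(z-s)f(s)\,ds.$$

Since $\mu_y=\nu(\cdot\mid s\le z)$, we have the exact formulas

$$\begin{gathered}m-m'=\sqrt{\delta'}\,\bar u,\qquad \frac\delta{\delta'}=1+\frac1D\int_{-\infty}^zf_a-|\bar u|^2,\qquad \zeta_i=\zeta'\sqrt{\delta'/\delta},\\ \sqrt{\delta'}\,\pi_i=\frac{f(z)}D,\qquad b_i=\frac{f_u(z)-f(z)\bar u}D.\end{gathered}\tag{6.2}$$

By Proposition 5.1, each of

$$f_\psi(z),\qquad \int_{-\infty}^zf_\psi,\qquad \int_{-\infty}^z(z-s)f(s)\,ds$$

differs from its value for $f_\psi=\varphi\mathbf e$ by at most

$$\mathcal E=C\Delta e^{-0.4z^2}+\mathrm{negl}.$$

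For $z>0$, integrate over the complementary half-line, using $\int f_\psi=\mathbf e$ and $\int sf=0$. Note also that $|z|\le n^C$.

*Case 1: $\varepsilon:=\mathcal E/\Phi(z)\le c(1+|z|)^{-2}$.* Then $D\asymp\Phi(z)$, and (6.2) gives

$$|\bar u|+|\delta/\delta'-1|\lesssim\varepsilon,\qquad |b_i|+|\sqrt\delta\,\pi_i-R(z)|+|\zeta_i-H(z)|\lesssim(1+|z|)\varepsilon.$$

We have $H(z)\gtrsim1/(1+|z|)$, so $\zeta_i\ge H(z)/2$ if $c$ is small. Since $F(H(z))=R(z)$ and $|F'(\zeta)|\le C/\zeta^2$, it follows that $|r_i|\lesssim(1+|z|)^3\varepsilon$. Therefore

$$D(r_i^2+|b_i|^2)\lesssim(1+|z|)^6\,\frac{\mathcal E^2}{\Phi(z)}\lesssim\Delta^2e^{-z^2/10}+\mathrm{negl}.$$

The negligible part of $\mathcal E$ stays negligible here because $\mathcal E\le\Phi(z)$.

*Case 2: $\mathcal E>c\,\Phi(z)(1+|z|)^{-2}$.* Now $D$ may be very small, and we use smoothness to cancel it. Let $L$ be the Lipschitz constant of $f$ on $(-\infty,z]$, and let $f_*$ be its maximum there.

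The area to the left of a maximizer is at least $f_*^2/(2L)$, so $D\ge f_*^2/(2L)$. A density bounded by $f_*$ has $\zeta'\ge D/(2f_*)$. Thus

$$f(z)^2/D\le2L,\qquad D/\zeta'^2\le8L.\tag{6.3}$$

We also have $|f_u|\le2f^{\rm reg}+n^Cf^{\rm ex}$. The first inequality in (6.3), applied to $f^{\rm ex}$, shows that $f^{\rm ex}(z)^2/D$ is negligible.

Both $m$ and $m'$ lie in $K_y$, so $\delta\asymp\delta'$ and $|\bar u|\lesssim1$. Using $F(\zeta)\le1/\zeta$ in (6.2), we obtain

$$D(r_i^2+|b_i|^2)\lesssim L+\mathrm{negl}\lesssim(1+\Delta)e^{-0.4\min(z,0)^2}+\mathrm{negl}.\tag{6.4}$$

Suppose the negligible part of $\mathcal E$ is the larger part. Then $\Phi(z)$ and $\Delta e^{-0.4z^2}$ are negligible, and hence so is (6.4).

Otherwise $\Delta\gtrsim e^{0.4z^2}\Phi(z)(1+|z|)^{-2}$. This gives $\Delta\gtrsim e^{0.3z^2}$ for $z\ge0$, and $\Delta\gtrsim e^{-0.12z^2}$ for $z<0$. In both ranges, (6.4) is $\lesssim\Delta^2e^{-z^2/10}+\mathrm{negl}$. ∎

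### 6.3. Summing along the localization path

**Lemma 6.3.** *Run the process of §2.1 with any prior on $\mathbb S$, and let $\mathsf C_j$ be the posterior covariance at time $t_j$. Then:*

*(a) $\displaystyle\sum_{t\le t_j<T}nh\,\mathbb E\operatorname{Tr}\mathsf C_j^2\le2\min(1,1/t)$ for every $t\ge0$.*

*(b) $\mathbb E\big[\mathrm{Var}(\langle Y_t,x^*\rangle\mid Y_t)^2\big]\le Cn^{-2}$.*

*Proof.* Conditionally on the past, the next increment of $Y$ is $hx^*$ plus Gaussian noise of covariance $(h/n)I$. The best linear estimator based on this increment reduces the mean squared error by

$$nh\operatorname{Tr}\big[\mathsf C_j^2(I+nh\,\mathsf C_j)^{-1}\big]\ge\tfrac12nh\operatorname{Tr}\mathsf C_j^2.$$

The posterior mean reduces it by at least as much. The error at time $t$ is at most $\min(1,1/t)$, as the estimators $0$ and $Y_t/t$ show. Telescoping proves (a).

For (b), the case $t=0$ is trivial. For $t>0$,

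$$2t\langle Y_t,x^*\rangle=|Y_t|^2+t^2-|B_t|^2/n.$$

By conditional Jensen, the expectation in (b) is at most $\frac1{16}\mathbb E(|B_t|^2/(nt)-1)^4\le Cn^{-2}$. ∎

**Proposition 6.4.** *Desideratum (d3) holds.*

*Proof.* *Removing a constraint.* By (2.1), every nonnegative function $f_0(G,Y_t)$ satisfies

$$\mathbb Ef_0=\mathbb E^{(i)}\,\mathbb E_{g_i}\big[f_0\,D/X_i\big].\tag{6.5}$$

Here $\mathbb E^{(i)}$ refers to the localization process of the system without constraint $i$, and $g_i$ is an independent Gaussian.

The event $\mathcal G_t$ implies $X_i\ge e^{-\sqrt n}$. It also implies three conditions that do not involve $g_i$: $Z^{(i)}\ge e^{-\eta n}$, $\sigma_y(S^{(i)})\ge e^{-\eta n}$, and the bound on $|y|$. We work under these conditions.

By (3.1), (6.5) and Hölder's inequality, Proposition 5.1 fails for some $i$ only on a negligible event. That event contributes negligibly to (d3), whose integrand is at most $1$. We omit it from the expectations below.

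*One row.* Let $\gamma=\langle g_i,m_0-m'\rangle/\sqrt{\delta_0}$. This is a centered Gaussian of variance at most $1$, and $1+\zeta_i(m_0)^2\lesssim(1+z^2)(1+\gamma^2)$. Gaussian integration gives $\mathbb E_{g_i}e^{-0.4z^2}\lesssim\sqrt{\delta_0}$.

Apply Lemma 6.2, and then Hölder's inequality with exponents $2,8,8,4$. Up to a negligible term,

$$\begin{aligned}&\mathbb E_{g_i}\Big[(1+\zeta_i(m_0)^2)(r_i^2+|b_i|^2)\frac D{X_i};\ \mathcal G_t\Big]\\&\qquad\lesssim\|\Delta\|_{L^4}^2\,\|e^{-z^2/20}\|_{L^8}\,\|1+\gamma^2\|_{L^8}\,\big\|X_i^{-1}\mathbf 1_{\{X_i\ge e^{-\sqrt n}\}}\big\|_{L^4}\lesssim\delta_0^{1/16}\,\mathsf v^2.\end{aligned}$$

To bound $\mathsf v$, write $m'=\delta_0y+(m'-m_0)$ in (3.3). Since $|m'-m_0|^2\le\delta_0$, we get $\mathbb Ea^2\lesssim\mathrm{Var}_\nu\langle y,x\rangle+\|\Sigma\|_{\rm op}$. Hence

$$\mathsf v^2\lesssim(1+t)^2\operatorname{Tr}\mathrm{Cov}(\nu)^2+\big(\mathrm{Var}_\nu\langle y,x\rangle\big)^2.$$

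*Summation.* The rows are exchangeable and $M\le\alpha n$. By Lemmas 6.1 and 6.3(b), the sum in (d3) is

$$\lesssim\sum_{t_j<T}nh\Big[(1+t_j)^{15/16}\,\mathbb E^{(1)}\operatorname{Tr}\mathsf C_j^2+\frac1{n(1+t_j)^2}+\frac1{n^2(1+t_j)}\Big]+\mathrm{negl}.$$

The last two terms sum to $O(1)$. For the first, Lemma 6.3(a) shows that the times with $1+t_j\in[2^l,2^{l+1})$ contribute $O(2^{-l/16})$. This is summable in $l$. ∎

## 7. Proof of main theorem

**Theorem 7.1.** *There is an absolute constant $\lambda_0>0$ such that the following holds whenever $\kappa\le0$ and $\alpha\Phi(\kappa)\le\lambda_0$. For $N\ge16$, Algorithm 1 runs in time $N\cdot\mathrm{poly}(n)$, and its output law $\hat\mu$ and estimate $\hat Z$ satisfy*

$$\mathbb E\,\mathrm{TV}(\hat\mu,\mu)+\mathbb E\min\{1,|\hat Z/Z-1|\}\lesssim\frac1{\log N}+\frac1{\sqrt n}.$$

*Both errors are counted as $1$ when $Z=0$. Taking $N=n$ gives Theorem 1.1.*

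*Proof.* *Part 1 (drift error).* Work on $\mathcal G_t$ and the event in (d2). Put $y=Y_t$ and $m=m(y)$.

A slab of width $\varepsilon$ has $\sigma$-measure at most $C\sqrt n\,\varepsilon$. Lemma 3.3(4) therefore gives $\langle g_i,m\rangle+k\ge e^{-Cn\log n}$ for all $i$. By Lemma 3.3(1) and (2.2), the Euclidean ball of radius $e^{-n^2}$ around $m$ lies in $\mathcal D_y$, and $\mathcal F_y$ varies by at most $n^{-2}$ on it.

Each step of the ellipsoid method multiplies the volume by at most $e^{-1/(2n+2)}$. After $n^5$ steps, some point of this ball has been cut away. That point is feasible, so it was removed by a gradient cut at a feasible center. By concavity, the value at this center is at least the value at the removed point. (If a gradient vanishes, that center is already optimal.) Thus $\mathcal F_y(\hat m)\ge\mathcal F_y(m)-n^{-2}$.

On the other hand, (d2) gives

$$\mathcal F_y(\hat m)\le\mathcal F_y(m)+\|\nabla\mathcal F_y(m)\|_*\,\|\hat m-m\|-\tfrac14\|\hat m-m\|^2.$$

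Hence

$$|\hat m-m|^2\le\delta_0\|\hat m-m\|^2\lesssim\delta_0\big(\|\nabla\mathcal F_y(m)\|_*^2+n^{-2}\big).$$

We always have $|\hat m-m|\le2$. Desiderata (d1)–(d3) now imply

$$\sum_{t_j<T}nh\,\mathbb E|\hat m(Y_{t_j})-m(Y_{t_j})|^2\lesssim1.\tag{7.1}$$

*Part 2 (path error).* Fix $G$. Let $P$ be the ideal law of the grid path together with $x^*$, and let $Q$ be the law of one proposal. Let $\mathcal K_G$ be the KL divergence between their path marginals.

Given the past, an ideal increment is a mixture of the laws $\mathcal N(hx,\frac hnI)$ over $x\sim\mu_{Y_{t_j}}$. Write $m=m(Y_{t_j})$. The $\chi^2$ divergence of this mixture from $\mathcal N(hm,\frac hnI)$ is

$$\mathbb E\,e^{nh\langle x-m,x'-m\rangle}-1\le(nh)^2\operatorname{Tr}\mathsf C_j^2,$$

where $x'$ is an independent copy of $x$. The inequality holds because the exponent is centered and has absolute value at most $1$.

Replacing $m$ by $\hat m_j$ in the Gaussian adds exactly $\frac{nh}2|m-\hat m_j|^2$ to the KL divergence. The chain rule, Lemma 6.3(a) and (7.1) give

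$$\mathbb E\,\mathcal K_G\lesssim1.$$

*Part 3 (tail of the weights).* Multiplying the Gaussian densities shows that $w:=dP/dQ=W/Z$. For $x\in S$, we also have $w=w_{\rm path}/\sigma_{Y_T}(S)$, where $w_{\rm path}$ is the likelihood ratio of the path marginals.

Since $E_P(\log w_{\rm path})_+\le\mathcal K_G+1$, Markov's inequality gives

$$\varepsilon_G:=P(w>\sqrt N)\le P\big(\sigma_{Y_T}(S)<\tfrac12\big)+\frac{\mathcal K_G+1}{\log(\sqrt N/2)}.$$

By (d4), $\mathbb E\,\varepsilon_G\lesssim1/\log N+n^{-1/2}$.

*Part 4 (resampling).* Let $w_1,\dots,w_N$ be the normalized weights of the proposals. Each has mean $1$ under $Q$. For measurable $A\subset\mathbb S$, exchangeability and Jensen's inequality give

$$\hat\mu(A)\ge N\,E_{Q^{\otimes N}}\Big[\frac{w_1\mathbf 1_A(x_1)}{w_1+\dots+w_N}\Big]\ge E_P\Big[\mathbf 1_A(x)\,\frac N{w+N}\Big],$$

where $0/0$ is read as $0$. Consequently

$$\mathrm{TV}(\hat\mu,\mu)\le E_P\frac w{w+N}\le\varepsilon_G+N^{-1/2}.$$

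For the volume, split each weight at $\sqrt N$. The upper part has mean $\varepsilon_G$, and the lower part has second moment at most $\sqrt N$. So $E|\hat Z/Z-1|\le2\varepsilon_G+N^{-1/4}$.

Averaging over $G$ proves the error bound. Each proposal makes $4n^9$ calls to a polynomial-time drift routine, which proves the running time. ∎

## Appendix A. Shattering at large load

*Proof of Theorem 1.2.* Split the rows into a fixed number $L$ of nearly equal blocks. Let $G^l$ be $G$ with its first $l$ blocks resampled, so that $G^0=G$ and $G^L$ is independent of $G$. Call $x\in S(G)$ *escaping* if at least one of the following holds:

1. For some $l$, a solution of $G^l$ makes an angle in $[1/k,2/k]$ with $x$.
2. A solution of $G^L$ makes an angle at most $2/k$ with $x$.

*A fixed solution rarely escapes.* Fix $x$ and condition on $x\in S(G)$. The rows of each $G^l$ remain independent. Their components orthogonal to $x$ remain standard Gaussian and independent of the values $h_i=\langle g_i,x\rangle$.

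For event 1, call a row *tight* if $h_i\le-k+1/k$. For event 2, call it tight if $h_i<-k$. Since $\varphi(k)/k\ge p$, each row is tight with probability at least $p$. There are at least $q=\lceil\lambda n/2\rceil$ tight rows, except with probability $e^{-c\lambda n}$.

Suppose $x\cos\theta+w\sin\theta$ is a solution of the relevant kind, where $w\perp x$ is a unit vector. In event 1, every tight row satisfies

$$\langle g_i,w\rangle\ge-\frac{k\theta^2/2+1/k}{\sin\theta}\ge-2$$

for large $k$. In event 2, a tight row forces $\theta>0$ and $\langle g_i,w\rangle\ge-k\theta^2/(2\sin\theta)\ge-2$.

Sum over $q$ tight rows to define

$$V(w)=\sum_i(-\langle g_i,w\rangle-2)_+.$$

For each $w$, its mean is $c_1q$ for an absolute constant $c_1>0$. Symmetrization and contraction [BLM13, Ch. 11] give $\mathbb E\inf_wV(w)\ge c_1q-C\sqrt{qn}$. This is at least $c_1q/2$ when $\lambda\ge\lambda_1$.

The infimum is a $\sqrt q$-Lipschitz function of the Gaussian entries, so it vanishes with probability at most $e^{-c_1^2q/8}$. Hence, for an absolute constant $c_*\in(0,1)$,

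$$\mathbb E\,\sigma(\text{escaping solutions})\le C(L+2)(1-p)^Me^{-c_*\lambda n}.$$

*Passing to $\mu$.* Apply Lemma 3.2 with $A=2\lambda$. For $k\ge k_0(\lambda)$, it gives $Z\ge e^{-(1+c_*/2)\lambda n}$ outside a negligible event. By Markov's inequality, the escaping solutions have exponentially small $\mu$-measure with probability $1-o(1)$.

The connected component of a non-escaping solution lies in a cap of angular radius $1/k$. Its $\mu$-measure is at most $k^{-(n-1)}/Z\le e^{-n}$ for large $k$.

*Stable algorithms.* Suppose a stable algorithm has expected TV error $o(1)$, and put $x_l=\mathcal A(G^l,\omega)$. Choose $L$ so that consecutive outputs make an angle below $1/k$ with probability $1-o(1)$.

With probability $1-o(1)$, each $x_l$ solves $G^l$ and $x_0$ is not escaping. Since event 2 fails, the angle between $x_0$ and $x_L$ exceeds $2/k$. The first $x_l$ whose angle with $x_0$ is at least $1/k$ then witnesses event 1, a contradiction. ∎
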